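\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{teo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Ow}{\mathcal{O}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Vb}{\mathbf{V}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\mathrm{Spec}}

\title{On the independence of $\ell$ along chains of subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in odd characteristic, the traces of the monodromy of a lisse sheaf along chains of subvarieties are independent of $\ell$. We deduce that Deligne's conjecture on companions holds on arbitrary normal varieties up to unipotent local monodromy.
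\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth, quasi-projective and geometrically connected scheme over a finite field $\F_q$ of characteristic $p$, with algebraic closure $k$. Let $V$ be a semisimple lisse Weil $\Qlb$-sheaf on $X$, and let $\sigma : \Qlb \rightarrow \overline{\Q}_{\ell'}$ be an isomorphism of fields, where $\ell,\ell' \neq p$. The theorems of L.~Lafforgue, Deligne and Drinfeld attach to $V$ its \textbf{$\sigma$-companion} $V'$: this is the semisimple lisse Weil $\overline{\Q}_{\ell'}$-sheaf whose Frobenius traces are the images by $\sigma$ of those of $V$.

A \textbf{link} in $X$ consists of a smooth $k$-variety $Z$, a morphism $g : Z \rightarrow X_k$ and two points $a,b \in Z(k)$; we say that it goes from $g(a)$ to $g(b)$. The sheaf $g^*V$ is semisimple (cf. \ref{facts}), hence has a canonical projection onto its constant part. We thus obtain a linear map
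$$
V_{g(a)} \longrightarrow H^0(Z,g^*V) \longrightarrow V_{g(b)}.
$$
A \textbf{chain} $\gamma$ from $x$ to $y$ is a finite sequence of consecutive links, and $\tau_\gamma : V_x \rightarrow V_y$ denotes the composition of the corresponding maps. Let $\Fr$ be the Frobenius endomorphism of $X_k$, and let $F : V_{\Fr(x)} \rightarrow V_x$ be the Weil structure. Our main result is the following:

\begin{teo}\label{teoA}(cf. \ref{proofA}) Assume that $p$ is odd. For any $m \geq 0$ and any chain $\gamma$ from a point $x$ to $\Fr^m(x)$, we have
$$
\Tr(F^m \tau_\gamma \,|\, V'_x) = \sigma \, \Tr(F^m \tau_\gamma \,|\, V_x).
$$
\end{teo}

In particular, $\Tr(F^m\tau_\gamma \,|\, V_x)$ belongs to the field generated by the Frobenius traces of $V$, since $V$ is its own companion for any automorphism fixing this field. We do not assume that $V$ is of geometric origin. For the empty chain, the theorem is the definition of $V'$. For $m=0$ and two subvarieties through $x$, it states that the angles between the corresponding spaces of invariants in $V_x$ are independent of $\ell$. When $V$ is constant along each link, the operator $\tau_\gamma$ is the monodromy of $V$ around a loop in a configuration of subvarieties. Such loops are the obstruction to Deligne's conjecture (\cite{WeilII}, 1.2.10), which predicts that companions exist on all \emph{normal} schemes. We obtain:

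\begin{teo}\label{teoB}(cf. \ref{proofB}) Assume that $p$ is odd. Let $V$ be a semisimple lisse Weil $\Qlb$-sheaf on a normal connected $\F_q$-scheme $X$ of finite type. Let $j : U \rightarrow X$ be a dense smooth open subscheme, and let $V'$ be the $\sigma$-companion of $V|_U$. Let $x$ be a closed point of $X$, and let $I_x$ be the local monodromy group of $V'$ at $x$, i.e. the image in $\GL(V')$ of $\pi_1(U \times_X X_{(\bar{x})})$.
\begin{itemize}
\item[$(i)$] The group $I_x$ is unipotent.
\item[$(ii)$] If $I_x$ is trivial, then $\det(1-TF_x \,|\, j_*V') = \sigma \det(1-TF_x \,|\, V)$.
\item[$(iii)$] The group $I_x$ is trivial if every positive power of $F_x$ has pairwise distinct eigenvalues on $V_{\bar{x}}$.
\end{itemize}
\end{teo}

Thus two lisse sheaves on a normal variety which are companions on a dense open subset are companions everywhere. Moreover, Deligne's conjecture holds for $V$, whatever the singularities of $X$, as soon as the condition in $(iii)$ holds at the singular closed points. Our results fall short of the full conjecture in two respects: we do not prove that the unipotent group $I_x$ is always trivial, and we do not treat $p=2$.

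For sheaves of rank $1$, class field theory shows that the geometric monodromy is finite (\cite{WeilII}, 1.3.4), and both theorems are then immediate. The geometric form of this theory, due to Deligne and extended to relative curves with arbitrary ramification by Guignard \cite{Gu}, rests on the sheaves $V^{[d]}$ on symmetric powers. These sheaves do not descend to a Picard scheme in higher rank, but we use them to reduce arbitrary chains to a single link with invariants of rank $1$ (cf. \ref{chainloop}).

In higher rank, companions were constructed by L.~Lafforgue on curves \cite{La} and by Drinfeld on smooth schemes \cite{Dr}, using \cite{De12}. Zheng treated quotient singularities \cite{Zh}, and D'Addezio studied the obstruction in the normal case and showed that it vanishes for certain singular varieties \cite{DA}. Chin \cite{Ch} and Drinfeld \cite{Dr2} proved that monodromy groups are independent of $\ell$ up to conjugation; this does not determine the relative position of two of them. Lu and Zheng proved that compatible systems are compatible along the boundary after a modification \cite{LZ}.

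Our proof is arithmetic. The traces in question, taken for all $\ell$ at once, generate a subring $A$ of $\prod_{\ell \neq p} \Q_\ell$, and we must show that $A = \Q$. We realize the elements of $A$ close to $1$ as self-intersections of twisted cycles on double coverings of surfaces. The discriminant of a quadratic space can be read off from an isometry without eigenvalue $\pm 1$, as in \cite{Za}. Applied to Frobenius, this shows that such elements are squares up to a rational factor. The main point is that the square roots belong to $A$ again, so that the process can be iterated. This produces points of a torus which are infinitely $2$-divisible modulo rational points, and rationality follows. The last step is close to arguments of Hoshi \cite{Ho} and Stix \cite{St} on the birational section conjecture. The monodromy groups that we need are computed by Katz's method of moments \cite{Ka} and a theorem of Guralnick and Tiep \cite{GT}, which depends on the classification of finite simple groups.

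\subsection*{Notation and conventions.} The prime $p$ is odd, and $\ell$ runs over the primes different from $p$. A variety is an integral quasi-projective $k$-scheme. Varieties and morphisms descend to a finite field $\F_q$, which we enlarge when needed; $\F_Q$ denotes a variable extension of $\F_q$. The \textbf{monodromy group} of a lisse sheaf is the image of the geometric fundamental group, and its Zariski closure is the \textbf{algebraic monodromy group}. We write $t_V$ for the trace function of $V$, and $t_V(\gamma) = \Tr(\tau_\gamma)$ for a closed chain $\gamma$.

\section{Preliminaries}

\subsection{\label{facts}} Let $X$ be a smooth geometrically connected $\F_q$-scheme. We use the following facts.
\begin{itemize}
\item[$(a)$] An irreducible lisse Weil sheaf on $X$ is a constant twist of one whose determinant has finite order. The latter is \'etale and pure of weight $0$, and its Frobenius traces lie in a number field (\cite{La}, VII.6--7; \cite{De12}, 3.1).
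\item[$(b)$] Companions exist on $X$ (\cite{Dr}, 1.1; \cite{Zh}, 0.2). By Chebotarev's theorem they are determined by their restrictions to a dense open subset $U$. In particular the companion of $V|_U$ extends to the companion of $V$, and companions of irreducible sheaves are irreducible.
\item[$(c)$] If $V$ is pure of weight $0$, then it is geometrically semisimple, and
\begin{equation}\label{equi}
Q^{-\dim X}\sum_{x \in X(\F_Q)} t_V(x) = \Tr(F_Q \,|\, H^0(X_k,V)) + O(Q^{-1/2}),
\end{equation}
cf. (\cite{WeilII}, 3.3.4, 3.4.1). Hence, for a semisimple sheaf, the dimension of the space of invariants along any smooth variety mapping to $X$ is the same for all its companions. Geometric irreducibility is therefore preserved by companions.
\item[$(d)$] On a curve, companions have the same Swan conductors (\cite{De73}, 9.8).
\end{itemize}

\begin{defi} A \textbf{system} on a smooth variety $X$ is a family $V = (V_\ell)_{\ell \neq p}$ of lisse $\Qlb$-sheaves on a model of $X$, pure of weight $0$, whose Frobenius traces are rational and independent of $\ell$. It is \textbf{good} if each $V_\ell$ is geometrically irreducible and carries a non degenerate symmetric form $\langle \, , \rangle : V_\ell \otimes V_\ell \rightarrow \Qlb$. It is \textbf{dominated} by a system $\Vb$ if, for each $\ell$, the geometric fundamental group acts on $V_\ell$ through the monodromy group of $\Vb_\ell$.
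\end{defi}

\subsection{\label{test}} The monodromy group of a lisse sheaf on a smooth variety $X$ is a compact $\ell$-adic Lie group, so its Frattini subgroup is open. We call the corresponding covering $X' \rightarrow X$ the \textbf{test covering}. A morphism from a smooth variety $Z$ to $X$ is surjective on monodromy groups as soon as $Z \times_X X'$ is connected. The test covering of an external direct sum is the product of the test coverings. Any finite subset of $X(k)$ lies in the image of a smooth affine curve over which $X'$ remains connected (\cite{Dr}, 2.15).

\begin{lem}\label{bertini} Let $\Phi : \mathcal{P} \times T \dashrightarrow Y$ be a rational map of smooth varieties. Assume that the induced map $\mathcal{P} \times T \times T \dashrightarrow Y \times Y$ is dominant, with geometrically irreducible generic fiber. Let $Y'$ be a connected finite \'etale covering of a dense open subset of $Y$. Then, for a general point of $\mathcal{P}$, the pullback of $Y'$ to $T$ is irreducible.
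\end{lem}

Let $\mathcal{T}$ be the pullback of $Y'$ by $\Phi$. Then $\mathcal{T} \times_{\mathcal{P}} \mathcal{T}$ is the pullback of $Y' \times Y'$, hence is irreducible. Thus the generic fiber of $\mathcal{T} \rightarrow \mathcal{P}$ is geometrically irreducible.

\begin{lem}\label{krasner} Let $\Vb$ be a system on a dense open subset $U$ of a smooth surface $S$, let $E \subset S$ be an integral curve meeting $U$, and let $x \in E \setminus U$. After finitely many blow-ups above $x$, the following holds at each point $x'$ above $x$ of the strict transform of $E$: this curve is smooth at $x'$, and for every $\ell$ the local fundamental groups at $x'$ of $U$ and of $E \cap U$ have the same image in $\GL(\Vb_\ell)$. This property persists under further blow-ups.
\end{lem}

This is a form of Kisin's local constancy theorem \cite{Ki}, uniform in $\ell$. Let $U' \rightarrow U$ be a finite \'etale covering on which the monodromy of $\Vb_2$ is a pro-$2$ group. By \ref{facts}$(d)$, every $\Vb_\ell$ is tame on every curve in $U'$, hence at every divisorial valuation of $U'$ (\cite{KS}, Th. 1.1).

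After blowing up, the henselian local ring at $x'$ is $k\{t,s\}$, with $E = \{s=0\}$ and $S \setminus U = \{t=0\}$. Choose an element of the \'etale $k\{t,s\}[1/t]$-algebra defined by $U'$ which is integral over $k\{t,s\}$ and which generates this algebra modulo $s$. Let $P$ be its characteristic polynomial. Modulo $s$, the discriminant of $P$ is $t^h$ times a unit, and $P$ splits over a finite separable extension $k\{t'\}$ of $k\{t\}$. We now blow up $n > 2h$ times, so that $s = t^n s_1$. The discriminant of $P$ is then $t^h$ times a unit of $k\{t,s_1\}$, and $P$ splits over $k\{t',s_1\}$ by Newton's lemma. Thus $U'$ is trivial over $k\{t',s_1\}[1/t']$, and each $\Vb_\ell$ is tame there. By Abhyankar's lemma, the restriction of $\Vb_\ell$ to $k\{t,s_1\}[1/t]$ is a pullback from $k\{t\}[1/t]$. Since $E$ is a section of this projection, the result follows.

\subsection{\label{contr}} Let $S$ be a smooth projective surface over $k$, and let $E \subset S$ be an integral nodal curve of arithmetic genus $p_a$, with $E^2 < 0$. Since $k$ is algebraic over $\F_p$, there is a contraction $c : S \rightarrow \overline{S}$ of $E$ onto a normal projective surface (\cite{Ar}, 2.9). Let $H$ be the pullback of a very ample line bundle on $\overline{S}$.

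\begin{lem}\label{ample} Let $M$ be a line bundle on $S$ with $M \cdot E \geq 2p_a+1$. For $m \gg 0$, the line bundle $M \otimes H^m$ is very ample, and its sections surject onto $H^0(E,M|_E)$.
\end{lem}

For $i \geq 0$, the line bundle $M(-iE)|_E$ is very ample and has no $H^1$. By the theorem on formal functions, we have $R^1c_*M(-iE) = 0$. Hence $H^1(S,M(-iE) \otimes H^m) = 0$ for $i=1,2$ and $m \gg 0$, and the sections of $M|_E$ and of $M(-E)|_E$ lift. Thus $M \otimes H^m$ is globally generated for $m \gg 0$, and it separates points and tangent vectors along $E$. One more factor $H$ separates the remaining ones.

\section{Loops and square roots}

\subsection{\label{loops}} A \textbf{loop} is a good system $V$ together with a closed link $\gamma = (Z,g,a,b)$ such that $H^0(Z,g^*V_\ell)$ has dimension $1$. If $v$ spans this line and $\langle v,v \rangle = 1$, then
$$
t_{V_\ell}(\gamma) = \langle v_a,v_b \rangle.
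$$
This number lies in $\Q_\ell$, since $V_\ell$ is isomorphic to its conjugates over $\Q_\ell$. The family $z = (t_{V_\ell}(\gamma))_\ell$ is the \textbf{value} of the loop. We denote by
$$
A \subseteq \prod_{\ell \neq p} \Q_\ell
$$
the $\Q$-vector space spanned by the values of all loops. The external product of two loops is a loop, whose value is the product of the values. Thus $A$ is a ring. The quadratic Kummer sheaf on $\mathbb{G}_m$, with the link given by the squaring map and the points $\pm 1$, is a loop of value $-1$. Hence every element of $A$ is a linear combination of values of loops with positive rational coefficients.

For $h \geq 1$, let $X^{(h)}$ be the quotient by $\mathfrak{S}_h$ of the open subset of $(X \times \Af^1)^h$ where the $h$ coordinates in $\Af^1$ are distinct. Let $V^{[h]}$ be the system on $X^{(h)}$ obtained by descent from $V^{\boxtimes h}$, twisted by the sign character. It is good if $V$ is good.

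\begin{prop}\label{chainloop} Let $V$ be a good system, and let $\gamma$ be a closed chain with links $(Z_i,g_i,a_i,b_i)_{i \in \mathbb{Z}/n}$. Assume that $h_i = \dim H^0(Z_i,g_i^*V)$ is non zero for all $i$, and set $h = \sum h_i$. Then $(-1)^{n-1} t_V(\gamma)/\prod h_i$ is the value of a loop with system $V^{[h]}$, whose link depends only on $\gamma$ and on the $h_i$. In particular, $t_V(\gamma) \in A$ for any closed chain $\gamma$.
\end{prop}

Set $H_i = H^0(Z_i,g_i^*V)$. Let $Z$ be the quotient by $\prod \mathfrak{S}_{h_i}$ of the open subset of $\prod (Z_i \times \Af^1)^{h_i}$ where the coordinates in $\Af^1$ are distinct. It maps to $X^{(h)}$, and the invariants of $V^{[h]}$ on $Z$ form the line $\bigotimes \Lambda^{h_i}H_i$. Choose distinct elements $c_{i,j} \in k$ for $1 \leq j \leq h_i$. Let $a \in Z$ be the point whose $i$-th block is $((a_i,c_{i,j}))_j$. Let $b$ be obtained from $a$ by replacing $(a_i,c_{i,1})$ by $(b_i,c_{i+1,1})$ for each $i$. The points $a$ and $b$ have the same image in $X^{(h)}$, and the two orderings differ by an $n$-cycle on the first slots of the blocks. The partial trace of the antisymmetrizing projector of $H_i^{\otimes h_i}$ over the last $h_i - 1$ factors is $h_i^{-1} \mathrm{id}$. The formula follows. If some $h_i$ vanishes then $t_V(\gamma)=0$, hence the last assertion.

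\begin{defi}\label{corner} A \textbf{corner} consists of a good system $W$ of rank $2n+1 \geq 7$ on a smooth variety $B$, and of two smooth subvarieties $B_0,B_1$ through a point $t$, such that for every $\ell$:
\begin{itemize}
\item[$\triangleright$] the algebraic monodromy group of $W_\ell$ contains $\SO(2n+1)$;
\item[$\triangleright$] on $B_i$, the sheaf $W_\ell$ is the orthogonal sum of a constant sheaf of rank $1$ and of a sheaf $R_i$ whose algebraic monodromy group contains $\SO(2n)$.
\end{itemize}
Let $\pi_i$ be the projector of $W_t$ onto the invariant line of $B_i$. The \textbf{angle} of the corner is $x = \Tr(\pi_0\pi_1)$. It belongs to $A$ by \ref{chainloop}.
\end{defi}

\begin{prop}\label{sqrt} The angle $x$ of a corner is $\ell$-integral for almost all $\ell$, and we have $x = cy^2$ for some $c \in \Q_{>0}$ and some $y \in A$.
\end{prop}

The Frobenius eigenvalues of $R_i$ have degree at most $2n$ over $\Q$, so there is a fixed integer $M$ such that any root of unity among them has order dividing $M$. The function $\det(g^M-1)$ does not vanish identically on $\SO(2n)$. By Chebotarev's theorem, there is therefore a field $\F_Q$, over which $t$ is rational, and points $t_i \in B_i(\F_Q)$ whose Frobenius $F_i$ has no eigenvalue $\pm 1$ on $R_i$. The characteristic polynomial $P_i$ of $F_i$ on $R_i$ is rational and independent of $\ell$. The projector $\pi_i$ is conjugate to $P_i(F_i)/P_i(1)$ by a path in $B_i$, and paths preserve a lattice. Hence $P_0(1)P_1(1)x$ is $\ell$-integral for all $\ell$. Moreover, the number
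$$
c_i = \det(F_i - F_i^{-1} \,|\, R_i)
$$
is rational and independent of $\ell$, and it is positive by purity.

Consider the good system $\Lambda^n W \boxtimes \Lambda^n W \boxtimes \Lambda^{2n}W$ on $B^3$. On the small diagonal, its invariants are spanned by the tensor $\kappa$ of the exterior product; indeed $\Lambda^nW$ occurs once in $W \otimes \Lambda^n W$ as a representation of $\SO(2n+1)$. Let $\widetilde{B}_i \rightarrow B_i$ be a connected finite \'etale covering on which $\det W$ is constant. We map $B \times \widetilde{B}_i$ to $B^3$ by $(u,u') \mapsto (u,\Fr_Q(u),u')$. The invariants on this variety are spanned by $\varphi \otimes \omega_i$, where $\varphi$ is the Weil structure of $\Lambda^n W$ and $\omega_i$ generates $\Lambda^{2n}R_i$. These three varieties form a closed chain, with vertices $(t_0,t_0,t_0)$, $(t,t,t)$ and $(t_1,t_1,t_1)$. Let $y \in A$ be its trace. Then $y^2$ is the product of the squared cosines between consecutive invariant lines at the three vertices.

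At $(t,t,t)$, the squared cosine is $x$, since $\Lambda^{2n}W$ is isometric to $W \otimes \det W$. At $(t_i,t_i,t_i)$, let $(e_j)$ be an orthonormal basis of $W$. The exterior product sends $\varphi = \sum_{|J|=n} F_i e_J \otimes e_J$ to
$$
\pm \frac{1}{n!}\Big(\sum_j F_ie_j \wedge e_j\Big)^n \in \Lambda^{2n}R_i.
$$
Up to sign, this is the Pfaffian of $F_i - F_i^{-1}$ on $R_i$ times a unit vector, so its square norm is $c_i$. The squared cosine at this vertex is thus $c_i/N$, where $N = \langle \kappa,\kappa \rangle \langle \varphi,\varphi \rangle$ is a positive integer depending only on $n$. We obtain $y^2 = c_0c_1x/N^2$.

\begin{prop}\label{powers} Let $x$ be the angle of a corner. There are polynomials $Q_j \in \Q[X]$, for $j \geq 0$, with the following properties.
\begin{itemize}
\item[$(a)$] For all $m$ we have $X^m = \sum_j c_{mj}Q_j$, with $c_{mj} \in \Q$ and $\sum_j |c_{mj}| \leq 3^m$.
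\item[$(b)$] If $y$ is the value of a loop, then the elements $-Q_j(x)y$ are the values of loops which all have the same link, and whose systems are all dominated by one system.
\end{itemize}
\end{prop}

Let $W_j \subseteq \mathrm{Sym}^j W$ be the good system of harmonic tensors. Its invariants on $B_i$ form a line. The cosine between these two lines at $t$ is $P_j(\theta)$, where $\theta^2 = x$ and where $P_j$ is the zonal polynomial of the sphere $S^{2n}$, normalized by $P_j(1)=1$. We define $Q_j$ by $Q_j(\theta^2) = P_j(\theta)^2$; it has degree $j$. By \ref{chainloop}, the element $-Q_j(x)$ is the value of a loop with system $W_j^{[2]}$ on a fixed link. All the $W_j^{[2]}$ are dominated by the direct image of $\mathrm{pr}_1^*W \oplus \Qlb$ from the space of ordered pairs. Taking the product with the loop of value $y$ proves $(b)$.

Let $\nu$ be the distribution of a coordinate on $S^{2n-1}$. By the product formula for spherical functions, the linear map $f \mapsto \int f(X+(1-X)s)\,d\nu(s)$ sends $P_j$ to $Q_j$. It multiplies $(1-X)^m$ by $\int (1-s)^m d\nu(s)$, which is at least $1$. Each power of $X$ is a convex combination of the $P_j$, being a positive definite zonal function. Hence the coefficients of $(1-X)^m$ in the basis $(Q_j)$ have absolute sum at most $2^m$, and $(a)$ follows from the binomial formula.

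\section{Double coverings of surfaces}

\subsection{\label{setup}} Let $S$ be a smooth projective surface, let $j : U \rightarrow S$ be a dense open subset, and let $V$ be a good system on $U$. Let $E_0,E_1,E_2$ be integral curves on $S$ meeting $U$. We make the following assumptions.
\begin{itemize}
\item[$(a)$] The curves $E_0$ and $E_2$ are smooth, and the singular points of $E_1$ are nodes lying in $U$. The curve $E_2$ is disjoint from $E_0 \cup E_1$. The curves $E_0$ and $E_1$ meet transversally at $D \geq 1$ points, which are smooth points of $E_1$ lying in $U$.
\item[$(b)$] For each $i$ and $\ell$, the invariants of $V_\ell$ on the normalization of $E_i \cap U$ are spanned by a vector $v_i$ with $\langle v_i,v_i \rangle = 1$. This vector extends to a section of the pullback of $j_*V_\ell$ to the normalization of $E_i$. We have $v_0 = v_1$ at the points of $E_0 \cap E_1$.
\item[$(c)$] We have $E_1^2<0$, and some divisor has intersection number $1$ with $E_1$.
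\end{itemize}
For each node $\nu$ of $E_1$, let $z_\nu \in A$ be the scalar product of the values of $v_1$ on the two branches.

\begin{prop}\label{double} For any integer $\lambda \geq 100(2p_a(E_1)+1)+D$, there is a corner whose angle $x$ satisfies
$$
x \cdot \Big(\lambda - \tfrac{1}{2}E_1^2 + \sum_\nu (1-z_\nu)\Big) \in \Q_{>0}.
$$
\end{prop}

The proof occupies the rest of this section.

\subsection{} For $I \subseteq \{0,1,2\}$, set $E_I = \sum_{i \in I}E_i$, and write $E = E_{\{0,1,2\}}$. Let $H$ be as in \ref{contr} for the curve $E_1$. By $(c)$ and \ref{ample}, there is a very ample line bundle $L_1$ of degree $2p_a(E_1)+1$ on $E_1$. Take a line bundle of degree $\lambda$ on $E_1$, and let $L$ be its product with a large power of $H$. By \ref{ample}, we can ensure that $L$ and all the $L^2(-E_I) \otimes L_1^{-100}$ are very ample, and that $2L \cdot E_i > E_i^2$ for $i=0,2$. In particular $L^2(-E_I)$ separates any $100$ points.

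Let $\alpha$ be a section of $L$ which does not vanish identically on any $E_i$, and which vanishes neither on $E \setminus U$ nor at the singular points of $E$. Consider the affine spaces
$$
\mathcal{B}_I = \alpha^2 + H^0(S,L^2(-E_I)) \subseteq \mathcal{B}_\emptyset = H^0(S,L^2).
$$
For $f \in \mathcal{B}_\emptyset$, let $\pi : Y_f \rightarrow S$ be the double covering $w^2 = f$. We enlarge $\F_q$ so that these data are defined over it and so that Frobenius fixes the $v_i$.

\subsection{} Fix $\ell$, and let $\Kc = j_{!*}(V_\ell[2])[-2]$. It is pure of weight $0$, and it is self-dual for a symmetric pairing $\Kc \otimes \Kc \rightarrow \Qlb$. Its trace function is rational and independent of $\ell$ by a theorem of Gabber (\cite{Fu}, Th. 3). By (\cite{Be}, 1.3), applied to the reduction of an integral model, $\Kc$ is micro-supported on a closed conical subset $\Lambda \subseteq T^*S$ of dimension $2$, which is the zero section over $U$. Let $\mathcal{B}^\circ_\ell \subseteq \mathcal{B}_\emptyset$ be the open set of sections $f$ such that $df(y) \notin \Lambda$ whenever $f(y)=0$.

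A general element $f$ of $\mathcal{B}_{\{0,1,2\}}$ lies in $\mathcal{B}^\circ_\ell$. Indeed, outside $E$ its $1$-jet at a point is arbitrary, and the claim follows by counting dimensions. On $E$, it vanishes only at the finitely many zeros of $\alpha$. These are smooth points of $E$ in $U$, and $df \neq 0$ there for general $f$.

For $f \in \mathcal{B}^\circ_\ell$, the surface $Y_f$ is smooth and $\pi$ is $\Lambda$-transversal. Hence the family of the $Y_f$ is locally acyclic for $\pi^*\Kc$, and $\pi^*\Kc$ is self-dual (\cite{Sa}, 8.13). The anti-invariant part of $H^i(Y_f,\pi^*\Kc)$ is the compactly supported cohomology of a quadratic twist of $\Kc$ on the affine surface $\{f \neq 0\}$. It vanishes for $i<2$ by Artin's theorem, and for $i>2$ by duality. The anti-invariant parts of $H^2(Y_f,\pi^*\Kc)(1)$ thus form a lisse orthogonal sheaf $\mathcal{W}_\ell$ on $\mathcal{B}^\circ_\ell$, pure of weight $0$. If $\chi$ is the quadratic character of $\F_Q$, then
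\begin{equation}\label{trace}
t_{\mathcal{W}_\ell}(f) = Q^{-1}\sum_{y \in S(\F_Q)} t_{\Kc}(y)\chi(f(y)).
\end{equation}

\begin{lem}\label{big} On $\mathcal{B}_I \cap \mathcal{B}^\circ_\ell$, the sheaf $\mathcal{W}_\ell$ is the orthogonal sum of a constant sheaf of rank $|I|$ and of a sheaf $R_I$ of rank at least $5$, whose algebraic monodromy group contains $\SO(R_I)$.
\end{lem}

Let $f$ be uniformly distributed in $\mathcal{B}_I(\F_Q)$. On $E_I$ we have $\chi(f(y)) = 1$, except at the zeros of $\alpha$. By \eqref{equi}, the points of $E_I$ contribute $|I| + O(Q^{-1/2})$ to \eqref{trace}. For $y \notin E_I$, the variables $\chi(f(y))$ are symmetric, of variance $1-Q^{-1}$, and any $100$ of them are independent. Their coefficients $Q^{-1}t_\Kc(y)$ are real and tend uniformly to $0$. The sum of the squares of these coefficients tends to $1$, since $V$ is geometrically irreducible. As $Q \rightarrow \infty$, the moments of order at most $100$ of the sum over $y \notin E_I$ therefore tend to those of a standard Gaussian variable. By H\"older's inequality, this remains true up to order $99$ if we restrict $f$ to $\mathcal{B}^\circ_\ell$.

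By \eqref{equi}, the first moment shows that the geometric invariants of $\mathcal{W}_\ell$ on $\mathcal{B}_I \cap \mathcal{B}^\circ_\ell$ have dimension $|I|$, with Frobenius eigenvalues equal to $1$. Let $R_I$ be their orthogonal complement. The other moments show that the invariants of $R_I^{\otimes 2m}$ have dimension $(2m-1)!!$ for $2m \leq 98$. Since $97!! > 4^{98}$, the rank of $R_I$ is at least $5$. By (\cite{GT}, 1.4), a reductive subgroup of $\mathrm{O}(d)$, with $d \geq 5$, which has only $105$ independent invariants in the eighth tensor power contains $\SO(d)$. This proves Lemma \ref{big}.

\subsection{} Let $\iota : C \rightarrow Y_f$ be the normalization of an integral nodal curve, and let $v$ be a section of $\iota^*\pi^*j_*V_\ell$ with $\langle v,v \rangle = 1$. The tensor product of the cycle class $\iota_*\Qlb \rightarrow \Qlb(1)[2]$ with $\pi^*j_*V_\ell$, followed by $j_*V_\ell \rightarrow \Kc$, yields a class $[C,v]$ in $H^2(Y_f,\pi^*\Kc)(1)$. The cup product of two such classes is computed on $C \times_{Y_f} C'$. For distinct curves meeting at smooth points above $U$, it is the sum of the local intersection numbers, weighted by $\langle v,v' \rangle$. For a single curve, the fiber product consists of the diagonal and of two points for each node. If $z_\nu$ denotes the scalar product on the branches of the node $\nu$, we thus have
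$$
[C,v]^2 = \deg N_\iota + 2\sum_\nu z_\nu = \iota(C)^2 + 2\sum_\nu (z_\nu - 1).
$$

For $f \in \mathcal{B}_{\{i\}} \cap \mathcal{B}^\circ_\ell$, the inverse image of $E_i$ is the union of two copies $E_i^\pm = \{w = \pm \alpha\}$ of $E_i$. We have $E_i^+ \cdot E_i^- = L \cdot E_i$, hence $(E_i^\pm)^2 = E_i^2 - L \cdot E_i$. The classes $u_i = [E_i^+,v_i] - [E_i^-,v_i]$ form a section of $\mathcal{W}_\ell$ on $\mathcal{B}_{\{i\}} \cap \mathcal{B}^\circ_\ell$. On $\mathcal{B}_{\{0,1,2\}} \cap \mathcal{B}^\circ_\ell$ we obtain
\begin{align*}
u_1^2 &= 2E_1^2 - 4\lambda + 4\sum_\nu (z_\nu-1), & u_0 \cdot u_1 &= 2D,\\
u_i^2 &= 2E_i^2 - 4L \cdot E_i < 0 \quad (i=0,2), & u_0 \cdot u_2 &= u_1 \cdot u_2 = 0.
\end{align*}
In particular the $u_i$ are non zero.

Let $J = \emptyset$ if the rank of $\mathcal{W}_2$ is odd, and let $J = \{2\}$ otherwise. Then $R_J$ has odd rank, and it contains $u_0$ and $u_1$, since $u_2$ spans the invariants on $\mathcal{B}_{\{2\}}$. Set $B = \mathcal{B}_J \cap \mathcal{B}^\circ_2$. Let $W$ be the system on $B$ formed by the companions of the $2$-adic sheaf $R_J$. By \eqref{trace}, the sheaf $W_\ell$ is isomorphic to the $\ell$-adic sheaf $R_J$ on $B \cap \mathcal{B}^\circ_\ell$. Set $B_i = B \cap \mathcal{B}_{J \cup \{i\}}$ for $i=0,1$, and let $t \in B \cap \mathcal{B}_{\{0,1,2\}}$. By Lemma \ref{big}, these data form a corner, and $u_i$ spans the invariant line of $B_i$.

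The function $\Tr(\pi_0\pi_1)$ is constant on the connected variety $B \cap \mathcal{B}_{\{0,1,2\}}$. For each $\ell$, we can therefore compute it at a point of $\mathcal{B}^\circ_\ell$. This gives $x \, u_0^2 \, u_1^2 = (u_0 \cdot u_1)^2$, hence Proposition \ref{double}.

\section{Sums of loops}

\subsection{\label{chart}} For $e \geq 1$, let $\Sigma_e$ be the total space of $\Ow(-e)$ over $P = \mathbb{P}^1_k$. We identify $P$ with the zero section, and we denote by $s$ the tautological section of the pullback of $\Ow(-e)$. Thus $\Sigma_1$ is the blow-up of the origin in $\Af^2$.

\begin{lem}\label{charts} Let $\Vb$ be a system on a smooth variety $X$, and let $(Z,g,a,b)$ be a closed link. There exist a smooth projective surface $S$, a morphism from a dense open subset $U \subseteq S$ to $X$, and an integral curve $E \subset S$ whose only singular point is a node $\nu \in U$, such that:
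\begin{itemize}
\item[$(a)$] the normalization $\widetilde{E}$ of $E \cap U$ maps to $X$ through $Z$, and the two branches of $\nu$ map to $a$ and $b$;
\item[$(b)$] the morphisms $U \rightarrow X$ and $\widetilde{E} \rightarrow Z$ are surjective on the monodromy groups of $\Vb_2$;
\item[$(c)$] the conclusion of Lemma \ref{krasner} holds at each point of $E \setminus U$;
\item[$(d)$] there is a morphism $\pi$ from an open neighbourhood $N$ of $E$ to $\Sigma_1$, such that $\pi^{-1}(P) = E$ as schemes, and such that $E \rightarrow P$ is finite and generically \'etale.
\end{itemize}
\end{lem}

Replacing $Z$ by $Z \times \Af^1$, we can assume that $a \neq b$. By \ref{test}, there is a smooth affine curve $C_1 \rightarrow Z$ through $a$ and $b$, and a smooth affine curve $C_2 \rightarrow X$ through the image of a third point of $C_1$, both surjective on monodromy groups. Glue $a$ to $b$, and glue $C_2$ to $C_1$ at the third point. This gives a connected affine nodal curve mapping to $X$, which we embed in some $X \times \Af^n$. A general complete intersection surface of large degree containing this curve is smooth along it. Let $U$ be a smooth connected neighbourhood of the curve in this surface, let $S$ be a smooth compactification of $U$, and let $E$ be the closure of the image of $C_1$. After blow-ups outside $U$, the properties $(a)$, $(b)$, $(c)$ hold, and $-E^2 \geq 2p_a(E)+1$.

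We apply Lemma \ref{ample} to $M = \Ow(-E)$, and we trivialize $H$ near $E$. We obtain two regular functions near $E$ which generate the ideal of $E$, and whose ratio is a local parameter at some smooth point of $E$. They define the morphism in $(d)$.

\subsection{\label{norm}} For each system $\Vb$ and each closed link $\gamma$, we fix data as in Lemma \ref{charts}. If $d$ is the degree of $E \rightarrow P$, we set
$$
C(\Vb,\gamma) = 202\,(p_a(E)+d).
$$
A \textbf{cost} of a loop $(V,\gamma)$ is any number $C(\Vb,\gamma)$ such that $\Vb$ dominates $V$. For $g \in A$, let $\|g\|$ be the infimum of $\sum r_jC_j$ over all expressions $g = \sum r_jz_j$, where $r_j \in \Q_{>0}$ and where $z_j$ is the value of a loop with cost $C_j$. This function is finite, subadditive and homogeneous under $\Q_{>0}$.

\begin{prop}\label{sum} If $g \in A$ and $\|g\|<1$, then $1-g$ is invertible in $A$, and its inverse is a positive rational multiple of the angle of a corner. In particular, $1-g$ belongs to $\Q_{>0}\cdot(A^\times)^2$, and $(1-g)^{-1}$ is $\ell$-integral for almost all $\ell$.
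\end{prop}

The last sentence follows from the first one and from \ref{sqrt}. Write $g = \sum_{j=1}^n r_jz_j$ with $n \geq 1$ and $\sum r_jC_j<1$. We denote by $V_j, \Vb_j, S_j, U_j, E'_j, N_j, \pi_j, d_j$ the data attached to the $j$-th loop, by $v'_j$ its invariant unit vector, and by $p_j$ the arithmetic genus of $E'_j$. Let $\Theta_j \subset P$ be a finite set such that, above $P \setminus \Theta_j$, the curve $E'_j$ is \'etale and lies in $U_j$. The morphism $\pi_j$ is then \'etale along $E'_j$ above $P \setminus \Theta_j$. Choose an integer $\mu$ such that the $m_j = \mu r_jd_j$ are even integers and such that
\begin{equation}\label{mu}
\mu\Big(1-\sum r_jC_j\Big) \geq 103.
\end{equation}
Set $e = 3+\sum m_j$, $D = \prod d_j$ and $n_j = m_jD/d_j = \mu Dr_j$.

\subsection{} Let $\Phi_j : \Sigma_e \dashrightarrow \Sigma_1$ be the rational map given by the pair of functions
$$
\big(\, s\,h_j\,(a_j+sa'_j),\ s\,h_j\,(b_j+sb'_j) \,\big).
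$$
Here $a_j,b_j$ are binary forms of degree $m_j$, the forms $a'_j,b'_j$ have degree $m_j+e$, and $h_j$ is a form of degree $e-m_j$ vanishing at $0$ and $\infty$. We take all of them general. Then $\Phi_j$ is defined on a neighbourhood of $P$, and it induces the map $\beta_j = [a_j:b_j]$ from $P$ to $P$. It also maps the fibers $\Sigma^0$ and $\Sigma^\infty$ of $\Sigma_e$ above $0$ and $\infty$ into $P$. The sets $\beta_j^{-1}(\Theta_j)$ are pairwise disjoint and avoid the zeros of all the $h_i$. The map $\Phi_j$ is \'etale at the points of $\beta_j^{-1}(\Theta_j)$.

Let $N$ be the pullback of $\prod N_j$ by $(\Phi_j)_j$, and let $E_1 \subset N$ be the inverse image of $P$. The curve $E_1$ is the fiber product over $P$ of the $\beta_j^*E'_j$, so it is finite of degree $D$ over $P$, and of degree $n_j$ over $E'_j$. At a point of $E_1$ above $\beta_j^{-1}(\Theta_j)$, the projection $N \rightarrow N_j$ is \'etale and the other coordinates lie in the $U_i$. At the remaining points of $E_1$, the projection $N \rightarrow \Sigma_e$ is \'etale and all coordinates lie in the $U_i$. Thus $N$ is smooth along $E_1$, and $E_1$ is nodal, with $n_j$ nodes above the node of $E'_j$. We have $E_1^2 = -eD$, and the multiplicativity of relative dualizing sheaves gives
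\begin{equation}\label{genus}
2p_a(E_1)-2 = -2D+\sum n_j(2p_j-2+2d_j).
\end{equation}

We apply Lemma \ref{bertini} to the maps from $\Sigma_e$ to $\Sigma_1^n$, and from $P$, $\Sigma^0$, $\Sigma^\infty$ to $P^n$. Its hypothesis holds: at two general points of the source, the values of $a_j+sa'_j$ and $b_j+sb'_j$, together with those of $h_j$ in the first case, depend linearly and surjectively on the parameters. As coverings, we take the products of the test coverings for the $\Vb_{j,2}$ on suitable open subsets of the $U_j$, respectively of the $E'_j$. We conclude that the inverse images in $N$ of the generic points of $\Sigma_e$, $P$, $\Sigma^0$, $\Sigma^\infty$ are irreducible, and that the corresponding monodromy groups are the full products.

\subsection{} Let $S$ be a smooth compactification of a smooth connected neighbourhood of $E_1$ in $N$. Let $U$ be the part of this neighbourhood which maps to $\prod U_j$, and let $V$ be the pullback of $\boxtimes_j V_j$ to $U$. Let $E_0$ and $E_2$ be the closures in $S$ of the inverse images of the generic points of $\Sigma^0$ and $\Sigma^\infty$. By the above and by \ref{facts}$(c)$, the system $V$ is good, and its invariants on each of $E_0,E_1,E_2$ are spanned by the pullback of $\bigotimes v'_j$. This section extends along $E_1$ by \ref{charts}$(c)$. At each of the $n_j$ nodes above the node of $E'_j$, we have $z_\nu = z_j$.

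Each of $E_0$ and $E_2$ meets $E_1$ transversally at $D$ points of $U$. We blow up points outside $E_1$ until $E_0$ and $E_2$ are smooth and disjoint, and satisfy the conclusion of Lemma \ref{krasner} outside $U$. We then blow up the $D$ points of $E_1 \cap E_2$, replacing $U$ each time by its inverse image. All the assumptions of \ref{setup} now hold, with $E_1^2 = -(e+1)D$.

Since $e$ is odd, the number $\lambda = \mu D + \frac12E_1^2 - \sum n_j$ is an integer. By \eqref{genus} and \eqref{mu}, we have
$$
100(2p_a(E_1)+1) + D - \tfrac12E_1^2 + \sum n_j \ \leq\ \sum n_jC_j + 103D \ \leq\ \mu D.
$$
Proposition \ref{double} therefore applies to $\lambda$. Since
$$
\lambda - \tfrac12E_1^2 + \sum_\nu(1-z_\nu) = \mu D - \sum n_jz_j = \mu D(1-g),
$$
this proves Proposition \ref{sum}.

\section{Rationality}

\begin{teo}\label{rational} The ring $A$ is equal to $\Q$.
\end{teo}

Let $z$ be the value of a loop. By \ref{sum}, for a small rational number $r>0$, the element $(1-rz)^{-1}$ is a rational multiple of the angle $x$ of a corner. It is thus sufficient to prove that $x \in \Q$.

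Let $\mathcal{H}$ be the Banach algebra of real power series $f = \sum c_mX^m$ such that $|f| = \sum |c_m|3^m$ is finite. By \ref{powers}, applied to the loops which occur in expressions of $y$ and $-y$, there is for each $y \in A$ a constant $C(y)$ such that
\begin{equation}\label{bound}
\|f(x)y\| \leq C(y)\,|f| \qquad \text{for all } f \in \Q[X].
\end{equation}

Let $K = \Q(\sqrt{-d}) \subset \mathbb{C}$ be an imaginary quadratic field in which $p$ does not split, and let $T$ be its norm one torus. Let $f \in \Q[X]$, and set $g = \varepsilon f$ for a rational number $\varepsilon$. If $|\varepsilon|$ is small enough, then $\|{-dg(x)^2}\|<1$, and $|g|\sqrt{d} < 1/10$ on the complex disc $\mathbb{D} = \{|X| \leq 4\}$. We assume this, and we set
$$
w(X) = \frac{1+g(X)\sqrt{-d}}{1-g(X)\sqrt{-d}}.
$$
By \ref{sum}, the element $1+dg(x)^2$ is invertible in $A$, so that $w(x) \in T(A)$.

\begin{lem}\label{divisible} For every $n \geq 0$, we have $w(x) = t_nw_n^{2^n}$ for some $t_n \in T(\Q)$ and some $w_n \in T(A)$.
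\end{lem}

We argue by induction on $n$, starting from $t_0=1$. For $n \geq 1$, we can arrange that $\mathrm{Re}(t_n)<0$, since $T(\Q)$ is dense in the unit circle. Set $R = \Q[X][(1+dg^2)^{-1}]$. Let $R'$ be the $R$-algebra which represents the solutions $\omega \in T$ of the equation $t_n\omega^{2^n} = w(X)$. It is finite \'etale, and free over $R$ with a basis $(e_i)$. The point $w_n$ defines a homomorphism $R' \rightarrow A$ sending $X$ to $x$. Let $b = N_{K/\Q}(1+\omega) \in R'$.

The $2^n$ solutions $\omega(X)$ are holomorphic on $\mathbb{D}$, and have modulus $1$ on the real axis. Hence $R' \otimes_R \mathcal{H} = \mathcal{H}^{2^n}$. Since $\mathrm{Re}\,w>0$ on $\mathbb{D}$, no solution takes the value $-1$. Thus $b = (1+\omega)^2/\omega$ has no zero on $\mathbb{D}$, and is positive on the real axis. It therefore has an inverse square root $\sum f_ie_i$, with $f_i \in \mathcal{H}$. We approximate the $f_i$ by polynomials in $\Q[X]$, and we obtain elements $u \in R'$ such that
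$$
1-bu^2 = \sum h_i \cdot (1+dg^2)^{-\delta}e_i,
$$
where $\delta$ is a fixed integer and where the $h_i \in \Q[X]$ are arbitrarily small in $\mathcal{H}$. By \eqref{bound} and \ref{sum}, the image of $bu^2$ in $A$ lies in $\Q_{>0}\cdot(A^\times)^2$ for a good enough approximation. The image of $u$ is then invertible, and
$$
N_{K/\Q}(1+w_n) = cy^2, \qquad c \in \Q_{>0}, \quad y \in A^\times.
$$
The number $c$ is a local norm from $K$ at infinity and at every $\ell \neq p$. By Hilbert reciprocity and Hasse's theorem, we have $c = N_{K/\Q}(\kappa)$ for some $\kappa \in K^\times$. The element $w_{n+1} = (1+w_n)/(\kappa y)$ lies in $T(A)$, and $w_n = (\kappa/\bar{\kappa})\,w_{n+1}^2$. This completes the induction.

\begin{lem}\label{unit} There exist $h \geq 1$ and $t \in T(\Q)$ such that $w(x)^h/t$ is a unit at every place prime to $p$, and such that its $2$-adic component has finite order.
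\end{lem}

By \ref{sum}, the element $(1+dg(x)^2)^{-1}$ is $\ell$-integral for almost all $\ell$. At such a prime, if $\ell \nmid 2d$, the element $w(x)$ is a unit, whether or not $g(x)$ is integral. Let $h$ be the class number of $K$. The valuations of $w(x)$ are those of an ideal $\mathfrak{a}/\bar{\mathfrak{a}}$, so that some $t \in T(\Q)$ has the same valuations as $w(x)^h$ outside $p$. With the notation of \ref{divisible}, all the valuations of $t_n^h/t$ are divisible by $2^n$. This holds above $p$ as well, because $p$ does not split. Hence $(t_n^h/t)^{12h}$ is a $2^n$-th power in $T(\Q)$. Thus $(w(x)^h/t)^{12h}$ is a $2^n$-th power in $T(A)$ for every $n$. Since $\bigcap_n T(\Q_2)^{2^n}$ is finite, the lemma follows.

\subsection{} We now prove Theorem \ref{rational}. Lemma \ref{unit} for $f=X$ and $\varepsilon \neq 0$ shows that the $2$-adic component $x_2$ of $x$ is algebraic. Let $f$ be its minimal polynomial, and assume that $f(x_\ell) \neq 0$ for some $\ell$. We choose $K$ such that $\ell$ splits and $p$ does not. We choose $\varepsilon$ small, and $\ell$-adically close to $1/(f(x_\ell)\sqrt{-d})$. Then $w(x)$ has non zero valuation at a place above $\ell$. On the other hand $w(x_2)=1$, so the element $t$ of Lemma \ref{unit} is a root of unity, and $w(x)$ is a unit at all places prime to $p$. This is a contradiction. The irreducible polynomial $f$ therefore vanishes at $x_\ell \in \Q_\ell$ for every $\ell \neq p$. By Chebotarev's theorem it has degree $1$, and $x \in \Q$.

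\section{Independence of $\ell$}

\subsection{\label{graphs}} Let $V$ be geometrically irreducible of rank $r$ on $X$. The stalk of $V \boxtimes V^\vee$ at $(x,x')$ is $\Hom(V_{x'},V_x)$. For $n \geq 0$, let $\Gamma_n : X \rightarrow X \times X$ be the map $x \mapsto (x,\Fr^n x)$. The invariants of $V \boxtimes V^\vee$ on $\Gamma_n$ are spanned by $F^n$, and the projector onto them is $u \mapsto r^{-1}\Tr(uF^{-n})F^n$. For $x,y \in X(\F_{q^n})$, the closed chain $\delta_{x,y}$ which goes from $x$ to $y$ along $\Gamma_0$ and back along $\Gamma_n$ therefore has trace $r^{-2}\,t_V(x)\,t_{V^\vee}(y)$.

\subsection{\label{proofA}} We now prove Theorem \ref{teoA}. After extending $\F_q$, we can assume that $m \in \{0,1\}$. By additivity, we can assume that $V$ is irreducible. If $m=0$, a further extension reduces us to the case where $V$ is geometrically irreducible. If $m=1$ and $V$ is not geometrically irreducible, then $F$ permutes its geometric isotypic components without fixed point, while $\tau_\gamma$ preserves them; the same holds for $V'$, and both traces vanish. After a constant twist, we can therefore assume that $V$ is geometrically irreducible, of rank $r$, with determinant of finite order.

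Suppose first that $m=0$. Let $K$ be the number field generated by the Frobenius traces, and let $d = [K:\Q]$. For each embedding $\iota : K \rightarrow \Qlb$, with $\ell$ arbitrary, we have a companion $V_\iota$. Two geometrically isomorphic companions differ by a constant twist of finite order. After extending $\F_q$, we can thus assume that the $d$ companions $V_{\iota_1},\dots,V_{\iota_d}$ for a given $\ell$ are pairwise not geometrically isomorphic. We claim that
\begin{equation}\label{sumiota}
\sum_{i=1}^d t_{V_{\iota_i}}(\gamma) \quad \text{is rational and independent of } \ell.
\end{equation}

Let $I_\ell$ be the direct image on $X^{(d)}$ of $V_{\iota_1} \boxtimes \dots \boxtimes V_{\iota_d}$, from the space of ordered configurations. It is geometrically irreducible by Mackey's criterion. Its traces are either zero or permanents of matrices $(\iota_i(t_V(x_j)))_{i,j}$, hence are rational and independent of $\ell$. It is self-dual, since duality permutes the $V_{\iota_i}$ by purity. Thus $I \boxtimes I$ is a good system. We map $X$ to $X^{(d)} \times X^{(d)}$ by letting one point of the first configuration vary, all the other coordinates being fixed. The pullback of $I_\ell \boxtimes I_\ell$ is geometrically a multiple of $\bigoplus V_{\iota_i}$, with a multiplicity independent of $\ell$. The claim follows from \ref{chainloop} and \ref{rational}.

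We now apply \eqref{sumiota} to $V \boxtimes V \boxtimes V^\vee$ and to the product of the chains $\gamma$ and $\delta_{x,y}$, made of equal length by inserting links with $Z = \Spec(k)$. We obtain that
$$
\sum_i \iota_i(\theta)\, t_{V_{\iota_i}}(\gamma)
$$
is rational and independent of $\ell$ for $\theta = t_V(x)t_{V^\vee}(y)$, where $x,y \in X(\F_{q^n})$. For large $n$, the functions $\iota_i \circ t_V$ on $X(\F_{q^n})$ are linearly independent by \eqref{equi}, so these elements $\theta$ span $K$ over $\Q$. By the non degeneracy of the trace form, there is an element $z \in K$ such that $t_{V_\iota}(\gamma) = \iota(z)$ for all $\ell$ and all $\iota$. This proves the theorem for $m=0$.

Suppose now that $m=1$. For large $n$, there are points $y \in X(\F_{q^n})$ and $y' \in X(\F_{q^{n+1}})$ such that $t_V(y)$ and $t_{V^\vee}(y')$ are non zero. Consider the following closed chain in $X \times X$. It goes from $(y,\Fr\, y)$ to $(x,\Fr\, x)$ along $\Gamma_1$, and then to $(x,x)$ along the reverse of $\gamma$ in the second factor. It continues to $(y',y')$ along $\Gamma_0$, and returns to $(y,\Fr\, y)$ along $\Gamma_{n+1}$. By \ref{graphs}, its trace on $V \boxtimes V^\vee$ is
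$$
r^{-3}\,\Tr(F\tau_\gamma \,|\, V_x)\; t_{V^\vee}(y')\; t_V(y).
$$
The case $m=0$, applied to this chain, completes the proof.

\subsection{\label{proofB}} We finally prove Theorem \ref{teoB}. We can assume that $X$ is affine, and that $x$ is rational over $\F_q$; then $X$ is geometrically connected. By (\cite{dJ}, 5.13, 5.15), there is a projective alteration $Y \rightarrow X$ with $Y$ smooth, and a finite group $G$ acting on $Y$ over $X$, such that $Y/G \rightarrow X$ is generically radicial. Since $X$ is normal, the fibers of $Y/G \rightarrow X$ are geometrically connected. By \ref{facts}$(b)$, the pullback of $V'$ extends to a lisse sheaf on $Y$, and this extension is $G$-equivariant. Let $\Omega$ be the dense open subset of a faithful linear representation of $G$ on which $G$ acts freely, and set
$$
Y' = (Y \times \Omega)/G.
$$
This scheme is smooth, quasi-projective and geometrically connected, and $V'$ descends to the $\sigma$-companion on $Y'$ of the pullback of $V$. Let $\Phi$ be the fiber of $Y'$ at $\bar{x}$. It is connected.

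The group $I_x$ is the monodromy group of $V'$ on $\Phi$. Indeed, the scheme $Y'_{(\bar{x})} = Y' \times_X X_{(\bar{x})}$ is normal and connected, and its generic fiber over $X_{(\bar{x})}$ is geometrically connected. Hence $I_x$ is the monodromy group of $V'$ on $Y'_{(\bar{x})}$. Now let $Y_1 \rightarrow Y$ be a $G$-equivariant finite \'etale covering, and consider its descent to $Y'$. Its set of connected components over $Y'_{(\bar{x})}$ is $\pi_0(Y_1 \times_X X_{(\bar{x})})/G$, and over $\Phi$ it is $\pi_0(Y_{1,\bar{x}})/G$. These two sets coincide by properness, which proves our assertion.

The sheaf $V$ is constant on $\Phi$. By \ref{facts}$(c)$, the sheaf $V'$ is constant along every link which maps to $\Phi$. For a closed chain $\gamma$ in $\Phi$, based at a point $y$, the operator $\tau_\gamma$ on $V'_y$ is therefore an element of $I_x$. These elements are dense in $I_x$, since any two points of a connected finite \'etale covering of $\Phi$ are joined by a chain of irreducible curves. On $V_y$, the operator $\tau_\gamma$ is the identity. By Theorem \ref{teoA}, applied to the iterates of $\gamma$, all the powers of $\tau_\gamma$ on $V'_y$ have trace equal to the rank. Thus $\tau_\gamma$ is unipotent, and so is every element of $I_x$. This proves $(i)$.

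If $I_x$ is trivial, then $V'$ is constant on $\Phi$, with value $(j_*V')_{\bar{x}}$. For $m \geq 1$, let $\gamma$ be a chain in $\Phi$ from $y$ to $\Fr^m(y)$. The traces of $F^m\tau_\gamma$ on $V_y$ and on $V'_y$ are those of $F_x^m$ on $V_{\bar{x}}$ and on $(j_*V')_{\bar{x}}$. Hence $(ii)$ follows from Theorem \ref{teoA}.

Lastly, a closed chain $\gamma$ in $\Phi$ is defined over some $\F_{q^m}$, and $\tau_\gamma$ then commutes with the Frobenius of $y \in Y'(\F_{q^m})$ on $V'_y$. The eigenvalues of the latter are the images by $\sigma$ of those of $F_x^m$ on $V_{\bar{x}}$. If they are pairwise distinct, then $\tau_\gamma$ is semisimple and unipotent, hence trivial. This proves $(iii)$.

\end{document}
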